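# S-duality and an exact formula for the Vafa–Witten invariants of ℙ² in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generating series of Euler characteristics of moduli of semistable sheaves on ℙ² have, in every rank, the modular completion and the quadratic holomorphic anomaly predicted by S-duality. We write the obstruction to modularity as a sum of Mordell-type integrals indexed by binary trees, and apply the circle method. This gives an exact Rademacher-type formula in every rank. In particular, for fixed coprime rank and degree, the moduli space of dimension $d$ has Euler characteristic asymptotic to $e^{\pi\sqrt d}/(4d^{3/2})$.

## 1. Introduction

Write $\mathbf e(x)=e^{2\pi ix}$, $q=\mathbf e(\tau)$ and $\tau_2=\operatorname{Im}\tau$. A *class* $\gamma$ is a Chern character of rank $r\ge1$. Put $c=c_1$, $\mu=c/r$ and $r\Delta=c^2/2r-\mathrm{ch}_2$. On $\mathbb P^2$ put $n(\gamma)=r\Delta-r/8$.

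Let $\bar\chi(\gamma)\in\mathbb Q$ be the generalized Euler characteristic of the semistable sheaves of class $\gamma$, recalled in §3. If $\gcd(r,c)=1$, it is the Euler characteristic of the smooth projective moduli space $\mathcal M(\gamma)$. The Vafa–Witten series are
$$h_{r,c}(\tau)=\sum_{\gamma=(r,c,*)}\bar\chi(\gamma)\,q^{n(\gamma)},\qquad c\in\mathbb Z/r .$$

### Previous results

Göttsche [G1] proved $h_{1,0}=\eta^{-3}$. In rank 2, Klyachko [K] and Yoshioka [Y1] computed the series, Vafa and Witten [VW] observed its mock modularity, and Bringmann and Manschot [BM] proved an exact formula. In rank 3, Manschot [M2] found the completion, and Bringmann and Nazaroglu [BN] proved an exact formula.

In general rank, the series or their refinements can be expressed through generalized Appell functions or indefinite theta series [M1, T]. Completions of these Appell functions are developed in [CM]. The precise anomaly equation was predicted on physical grounds [MNVW, AMP], and Alexandrov [Al] derived closed formulas starting from that prediction. See [Ar, §5] for a recent statement of the conjecture.

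To my knowledge, for $r\geq4$ the anomaly equation had not been proved, and no exact or asymptotic formula for $\bar\chi$ was known. We prove all three.

### New results

A *splitting* is an ordered decomposition $(r,c)=(r',c')+(r'',c'')$ with $r',r''\ge1$. For a splitting put
$$\nu=\frac{r''c'-r'c''}{\sqrt{rr'r''}}.$$
For $\tau\in\mathbb H$ and $\operatorname{Im}w\le0$ define recursively
$$\hat h_{r,c}(\tau,w)=h_{r,c}(\tau)+\frac3{8\pi}\sum_{\rm splittings}\sqrt{rr'r''}\int_0^\infty\frac{e^{-\pi i(w-is)\nu^2}\,(\hat h_{r',c'}\hat h_{r'',c''})(\tau,w-is)}{(s-i(\tau-w))^{3/2}}\,ds. \tag{1}$$

**Theorem A.** *For every $r\ge1$ the series $h_{r,c}$ converge on $\mathbb H$. For $\operatorname{Im}w<0$,*
$$\hat h_{r,c}(\tau+1,w+1)=\mathbf e\Big(-\frac{(r-1)c^2}{2r}-\frac r8\Big)\hat h_{r,c}(\tau,w),$$
$$\hat h_{r,c}\Big(-\frac1\tau,-\frac1w\Big)=\frac{(-1)^{r-1}}{\sqrt r\,(-i\tau)^{3/2}}\sum_{j \bmod r}\mathbf e\Big(-\frac{cj}r\Big)\hat h_{r,j}(\tau,w).$$

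At $w=\bar\tau$, equation (1) is the integrated form of the holomorphic anomaly equation
$$\partial_{\bar\tau}\hat h_{r,c}=\frac{3}{8\pi i\,(2\tau_2)^{3/2}}\sum_{\rm splittings}\sqrt{rr'r''}\;\bar q^{\,\nu^2/2}\,\hat h_{r',c'}\hat h_{r'',c''}.$$
Theorem 9 below also gives modularity for every del Pezzo blow-up of $\mathbb P^2$ and every ample polarization.

For $M=\begin{pmatrix}a&*\\k&d\end{pmatrix}\in \mathrm{SL}_2(\mathbb Z)$ with $k>0$, Theorem A gives
$$\hat h_r(M\tau,Mw)=(-i(k\tau+d))^{-3/2}\rho(M)\,\hat h_r(\tau,w),\qquad \rho(M)=(-1)^{r-1}\chi_\eta(M)^{-3r}\,\overline{\Psi(M)}. \tag{2}$$
Here $\eta(M\tau)=\chi_\eta(M)(-i(k\tau+d))^{1/2}\eta(\tau)$. The matrix $\Psi$ is the unitary theta multiplier of the root lattice $R=A_{r-1}$, with fundamental weights $\omega_j$ and $\omega_0=0$:
$$\Psi(M)_{jl}=\frac1{\sqrt{rk^{r-1}}}\sum_{x\in(R+\omega_j)/kR}\mathbf e\Big(\frac{ax^2-2x\cdot\omega_l+d\omega_l^2}{2k}\Big).$$
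Indeed, this automorphy factor agrees with that of Theorem A on the two generators.

Consider planar rooted binary trees $T$ whose leaves are labelled by classes $\gamma_i$. Each vertex $v$ carries the total rank and degree $(r_v,c_v)$ of its leaves. An internal vertex $v$ with children $v',v''$ defines a splitting, hence a number $\nu_v$, and we attach to it a real variable $x_v$. Put
$$n_T=\sum_i n(\gamma_i),\qquad m_T=n_T-\tfrac12\sum_v\nu_v^2,\qquad p_T(x)=-n_T-\tfrac12|x|^2,$$
$$W_T(x)=\prod_i\bar\chi(\gamma_i)\ \prod_v\frac{3\sqrt{r_vr_{v'}r_{v''}}}{4\pi}\cdot\frac{x_v^2}{\sum_{u\preceq v}(x_u^2+\nu_u^2)}.$$
The last sum is over the internal vertices of the subtree rooted at $v$, including $v$. Let $\mathcal T_r$ be the set of trees of total rank $r$ and total degree $c_T\in\{0,\dots,r-1\}$. For a tree with one leaf, integration over $x$ is omitted.

**Theorem B.** *Let $\gamma$ have any rank $r$ and degree $c$, and suppose $n=n(\gamma)>0$. Then*
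$$\bar\chi(\gamma)=2\pi\sum_{k\ge1}\ \sum_{\substack{T\in\mathcal T_r\\ n_T<0}}\frac{\mathrm{Kl}_k(\gamma,T)}k\int_{p_T(x)>0}W_T(x)\Big(\frac{p_T(x)}n\Big)^{5/4}I_{5/2}\Big(\frac{4\pi\sqrt{n\,p_T(x)}}k\Big)dx,$$
*with absolute convergence. Here*
$$\mathrm{Kl}_k(\gamma,T)=\sum_{d\in(\mathbb Z/k)^\times}\overline{\rho(M)_{c_T,c}}\ \mathbf e\Big(\frac{dn+am_T}k\Big),$$
*where $M\in\mathrm{SL}_2(\mathbb Z)$ has bottom row $(k,d)$ and top left entry $a$.*

Up to twisting by line bundles, the right side involves only the finitely many invariants with $r_i\le r$ and $r_i\Delta_i<r/8$.

**Corollary C.** *Fix $r$ and put $D=2rn(\gamma)$. As $D\to\infty$,*
$$\bar\chi(\gamma)=\frac{e^{\pi\sqrt D}}{4D^{3/2}}\Big(1-\frac{C_r}{D^{1/4}}+O_r(D^{-1/2})\Big),\qquad C_r=\frac{3r^3}{4\sqrt2\,\pi}\sum_{s=1}^{r-1}\frac1{(s(r-s))^{3/2}}.$$

In the coprime case $D=\dim\mathcal M(\gamma)+\frac34r^2-1$, which gives the statement in the abstract. The value $C_3=81/(8\pi)$ agrees with [BN, Corollary 1.2].

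### Method

Theorem B uses the idea of Bringmann's work on partition ranks [Br]: make the failure of modularity explicit at every cusp as a Mordell integral, bound it uniformly, and run the circle method. As in [BM, BN], we keep the growing part of each integral.

The main task is to obtain the transformation law in all ranks. We smooth Joyce's wall-crossing coefficients [J] by Gaussians, in the spirit of [Z, ABMP], and show that the result satisfies a quadratic differential equation. By induction on the rank, the failure of modularity is then independent of the polarization. Finally we compare the two blow-downs of the sextic del Pezzo surface, which forces the failure to vanish. Cremona symmetry has been used for other sheaf invariants, for example in [G3].

## 2. Smoothed wall-crossing coefficients

Let $I$ be a finite set with masses $r_i>0$. For $\emptyset\ne A\subseteq I$ and $x,y\in\mathbb R^I$ put
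$$r_A=\sum_{i\in A}r_i,\qquad x_A=\frac1{r_A}\sum_{i\in A}r_ix_i,\qquad (x,y)=\sum_i r_i(x_i-x_I)(y_i-y_I).$$
Write $|x|^2=(x,x)$ for such vectors.

Work in the free associative $\mathbb Q$-algebra on letters $e_i$, modulo words with a repeated letter. It is graded by the subsets of $I$. Every element with constant term 1 is uniquely of the form
$$\Pi_y(u)=\prod_{s\ \text{decreasing}}\exp\Big(\sum_{y_A=s}u_A\Big),\qquad \deg u_A=A.$$
Define $U_A(x,y)$ by $\Pi_y(U(x,y))=\Pi_x(e)$, where the family $e$ consists of the letters alone.

By the Baker–Campbell–Hausdorff formula, $U_A$ is a Lie polynomial. It depends only on $x|_A$ and $y|_A$ modulo constants, and takes finitely many values. We have $U_{\{i\}}=e_i$ and
$$U_{\{1,2\}}=\tfrac12\big(\operatorname{sgn}(x_1-x_2)-\operatorname{sgn}(y_1-y_2)\big)[e_1,e_2]. \tag{3}$$
We regard a set partition $\mathcal P$ of $I$ as an index set, with masses $r_A$ and coordinates $y_A$.

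**Lemma 1.**

(a) $U_I(x,z)=\sum_{\mathcal P}U_{\mathcal P}(y,z)\big((U_A(x,y))_{A\in\mathcal P}\big)$.

(b) *If $U_I(x,y)\ne0$, then $(x,y)\le0$.*

(c) *As distributions in $y$, summing over two-block partitions of $I$,*
$$d_yU_I=-\sum_{\{A,B\}}\delta(y_A-y_B)\,[U_A,U_B]\,d(y_A-y_B).$$

*Proof.* (a) Apply the defining identity with the set of all nonempty subsets as index set, and substitute $U_A(x,y)$ for the letter $A$. Products of overlapping degrees vanish. Now use uniqueness of the factorization.

(b) Put $\sigma=y_I$. Since
$$(x,y)=\int_{\mathbb R}\sum_{x_i>s}r_i(y_i-\sigma)\,ds,$$
if $(x,y)>0$ then some set $A=\{i:x_i>s\}$ has $y_A>\sigma$. We have $\Pi_x(e)=GG'$, where $G$ uses only the letters in $A$ and $G'$ only the others.

Every element with constant term 1 factors uniquely into three factors, with degrees of $y$-slope $>\sigma$, $=\sigma$ and $<\sigma$ respectively. Write $G=G_+G_0G_-$ in this way. Then $GG'$ and $G_0G_-G'$ have the same middle factor.

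The element $G_0G_-G'$ lies in the subalgebra spanned by the degrees $C$ with $\sum_{i\in C\cap A}r_i(y_i-\sigma)\le0$. So do its middle factor and the logarithm of that factor. The degree $I$ is not among these, so $U_I=0$.

(c) The function $U_I$ is constant on the chambers of a hyperplane arrangement. Let $y^0$ be a generic point of one hyperplane, and let $y^\pm$ be nearby points on its two sides. Apply (a) to $x,y^-,y^+$. By (b), only partitions on which $A\mapsto y_A^0$ is constant contribute. By genericity these are $\{I\}$ and at most one partition $\{A,B\}$, for which $U_A,U_B$ are constant near $y^0$. Formula (3) gives the jump. ∎

For a Lie polynomial $V$ of degree $A$, define a polynomial $P(V;\xi)$ in $\xi\in\mathbb R^A$, linear in $V$, by $P(e_i;\xi)=1$ and
$$P([V,V'];\xi)=r_Ar_B(\xi_A-\xi_B)\,P(V;\xi)P(V';\xi)\qquad(\deg V'=B).$$
This is well defined, being evaluation at $e_i=e_{(r_i,r_i\xi_i)}$ in the Lie algebra $[e_{(r,s)},e_{(r',s')}]=(r's-rs')e_{(r+r',s+s')}$. It is homogeneous of degree $|A|-1$, and unchanged when a constant is added to $\xi$.

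Let $g_i$ be independent centred Gaussians of variance $t/r_i$. The mean $g_A$ is independent of $(g_i-g_A)_{i\in A}$. Induction on brackets therefore gives
$$\mathbb E\,P(V;\xi+\kappa g)=P(V;\xi)\qquad(\kappa\in\mathbb R). \tag{4}$$
Define
$$\Phi_I(x;y,\xi,\kappa,t)=\mathbb E\,P\big(U_I(x,y+g);\,\xi+\kappa g\big).$$
Let $\varrho(x,y)$ be the distance from $y$ to $\{z:(x,z)\le0\}$. By Lemma 1(b),
$$\Phi_I\ll(1+|y|+|\xi|)^{O(1)}\,e^{-\varrho(x,y)^2/2t} \tag{5}$$
for bounded $\kappa$ and $t$. The first derivatives in $y,\kappa,t$ obey the same bound when $t$ is also bounded away from zero.

For scalars $y,\xi$, and $g$ with density $p_t(g)=(2\pi t)^{-1/2}e^{-g^2/2t}$, put
$$\psi(y,\xi,\kappa,t)=-\tfrac12\mathbb E\big[\operatorname{sgn}(y+g)(\xi+\kappa g)\big].$$
Direct calculation gives
$$\partial_y\psi=-(\xi-\kappa y)p_t(y),\qquad \partial_\kappa\psi=-t\,p_t(y),\qquad \partial_t\psi\big|_{\xi=\kappa y}=-\tfrac\kappa2p_t(y). \tag{6}$$
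Let $\psi_{A,B}$ be $\sqrt{r_Ir_Ar_B}\,\psi$, with first two arguments $\sqrt{r_Ar_B/r_I}\,(y_A-y_B,\ \xi_A-\xi_B)$.

**Lemma 2.** *If $d$ is the differential in $(y,\kappa,t)$, then*
$$d\Phi_I=\sum_{\{A,B\}}\Phi_A\Phi_B\,d\psi_{A,B}.$$

*Proof.* Put $\phi_I(y,\xi)=P(U_I(x,y);\xi)$, a distribution in $y$ and a polynomial in $\xi$. Put $\mathsf D_{y\xi}=\sum r_i^{-1}\partial_{y_i}\partial_{\xi_i}$, and define $\mathsf D_{yy}$ and $\mathsf D_{\xi\xi}$ similarly. By (4), $\mathsf D_{\xi\xi}\phi_I=0$.

Gaussian integration by parts shows that $\partial_{y_i}\Phi_I$, $\partial_\kappa\Phi_I$ and $\partial_t\Phi_I$ equal $\mathbb E(\mathsf D\phi_I)(y+g,\xi+\kappa g)$, where respectively
$$\mathsf D=\partial_{y_i},\qquad t\,\mathsf D_{y\xi},\qquad \tfrac12\mathsf D_{yy}+\kappa\,\mathsf D_{y\xi}.$$
The same holds for $\psi_{A,B}$, with $\phi_I$ replaced by
$$f_{A,B}=-\tfrac12r_Ar_B\operatorname{sgn}(y_A-y_B)(\xi_A-\xi_B).$$

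Lemma 1(c) gives $\partial_{y_i}\phi_I=\sum\phi_A\phi_B\,\partial_{y_i}f_{A,B}$. The three factors depend on three mutually orthogonal groups of coordinates. So no cross terms arise from the second derivative, and $\mathsf D\phi_I=\sum\phi_A\phi_B\,\mathsf Df_{A,B}$ for each of the three operators. The corresponding components of $g$ are independent, so the expectation factors. ∎

## 3. Geometry and the Cremona relation

Let $X$ be the blow-up of $\mathbb P^2$ at $m$ general points, $0\le m\le8$. Write $H$ for the line class, $E_j$ for the exceptional curves and $K$ for the canonical class. The lattice $\Lambda=H^2(X,\mathbb Z)$ is unimodular of rank $b=m+1$ and signature $(1,m)$. Put $n(\gamma)=r\Delta-r(b+2)/24$.

For $m=3$ there is a second blow-down to $\mathbb P^2$, with
$$H'=2H-E_1-E_2-E_3,\qquad E_i'=H-E_j-E_l\quad(\{i,j,l\}=\{1,2,3\}).$$
Let $\mathcal H=\{J\in\Lambda_{\mathbb R}:J^2=1,\ J\cdot H>0\}$. Call $J\in\mathcal H$ *admissible* if it is proportional to an ample divisor, or is $H$, or is $H'$ when $m=3$.

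For a decomposition $\gamma=\sum\gamma_i$ put $\boldsymbol\mu=(\mu_i)$ and $Q=\sum r_i(\mu_i-\mu)^2$. Then
$$\sum r_i\Delta_i=r\Delta+Q/2. \tag{7}$$
Let $\|\boldsymbol\mu\|$ be a fixed Euclidean norm of $(\mu_i-\mu)_i$.

**Lemma 3.** *For fixed ranks and $J_0,J$ in a compact subset of $\mathcal H$, there is $\delta>0$ with*
$$Q-2\varrho(J_0\cdot\boldsymbol\mu,J\cdot\boldsymbol\mu)^2\le-\delta\|\boldsymbol\mu\|^2 .$$

*Proof.* We may assume $\mu=0$. Put $x=J_0\cdot\boldsymbol\mu$. If $x=0$, use that $J_0^\perp$ is negative definite.

Otherwise write $\mu_i=(x_i/|x|)\alpha+\mu_i'$ with $\alpha=\sum r_ix_i\mu_i/|x|$. Then $\mu_i'\in J_0^\perp$ and
$$J_0\cdot\alpha=|x|,\qquad \varrho=\max(J\cdot\alpha,0),\qquad Q=\alpha^2+\sum r_i\mu_i'^2.$$
By compactness it suffices to show that $\alpha^2-2\max(J\cdot\alpha,0)^2<0$ whenever $\alpha\ne0$ and $J_0\cdot\alpha\ge0$. If $J\cdot\alpha>0$, this is the Hodge index theorem. If $J\cdot\alpha\le0$, then $\alpha$ is orthogonal to a point of the segment $[J_0,J]$, so $\alpha^2<0$. ∎

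### Definitions and quoted results

For admissible $J$, let $\mathsf S_\gamma(J)\in\mathbb Q(\lambda)$ be $\lambda^{\chi(\gamma,\gamma)}$ times the virtual Poincaré function of the stack of torsion-free $J$-slope-semistable sheaves of class $\gamma$. Here $\mathbb A^1$ has Poincaré function $\lambda^2$. Use the algebra
$$\mathbf z^\gamma\mathbf z^{\gamma'}=\lambda^{\langle\gamma,\gamma'\rangle}\mathbf z^{\gamma+\gamma'},\qquad \langle\gamma,\gamma'\rangle=K\cdot(r'c-rc'),$$
and put $e_\gamma=\mathbf z^\gamma/(\lambda-\lambda^{-1})$. Following [J], define $\epsilon_\gamma(J)$ by
$$1+\sum_{J\cdot\mu=s}\mathsf S_\gamma(J)\mathbf z^\gamma=\exp\Big(\sum_{J\cdot\mu=s}\epsilon_\gamma(J)e_\gamma\Big).$$
Then $\bar\chi_J(\gamma)=\epsilon_\gamma(J)|_{\lambda=1}$; Proposition 6 confirms that this value exists. Let $h^J_{r,c}=\sum\bar\chi_J(\gamma)q^{n(\gamma)}$, which depends only on $c\in\Lambda/r\Lambda$.

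We use the following known results.

**(I1)** The stacks are of finite type, and are empty unless $\Delta\ge0$ [HL, Y2]. In rank one, $h^J_{1,0}=\eta^{-b-2}$ [G1].

**(I2)** *Wall-crossing* ([Y2], [Mo, Proposition 7.1]). Fix $\gamma$ and $J_2$. If $J_1$ is sufficiently close to $J_2$, then
$$\mathsf S_\gamma(J_2)\mathbf z^\gamma=\sum\prod_i\mathsf S_{\gamma_i}(J_1)\mathbf z^{\gamma_i}.$$
The sum is over decompositions of $\gamma$ with equal $J_2$-slopes and strictly decreasing $J_1$-slopes.

**(I3)** *Blow-up* ([Y2], [G2], [Mo, Proposition 7.3]). For fixed $(r,c)$, the series $\sum\mathsf S_\gamma(H)q^{n(\gamma)}$ on $X$ is the corresponding series on $\mathbb P^2$ for $(r,c\cdot H)$, multiplied by $\prod_j\mathcal B_{r,c\cdot E_j}$. Here
$$\mathcal B_{r,j}=\eta^{-r}\sum_{\substack{a\in\mathbb Z^r\\ a_1+\dots+a_r=j}}\lambda^{\sum_{i<l}(a_i-a_l)}\,q^{(a_1^2+\dots+a_r^2-j^2/r)/2}.$$

The series $\mathcal B_{r,j}$ is even and $r$-periodic in $j$. By (7), (I1) and the Hodge index theorem, each $\epsilon_\gamma$ is a finite sum and vanishes unless $\Delta\ge0$.

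Concatenating vectors $a,a'$ of lengths $r,r'$ and sums $j,j'$ adds $r'j-rj'$ to the exponent of $\lambda$. This is exactly the contribution of one exceptional curve to $\langle\gamma,\gamma'\rangle$. So the substitution in (I3) is an algebra homomorphism, and **(I3) also holds with $\epsilon$ in place of $\mathsf S$** (compare [Al]).

The next statement is Joyce's form of the wall-crossing formula. We derive it from (I2) because $H$ and $H'$ need not be ample.

**Lemma 4.** *For admissible $J_0,J$,*
$$\epsilon_\gamma(J)e_\gamma=\sum_{\ell\ge1}\frac1{\ell!}\sum_{\gamma_1+\dots+\gamma_\ell=\gamma}U_{\{1,\dots,\ell\}}(J_0\cdot\boldsymbol\mu,J\cdot\boldsymbol\mu)\big((\epsilon_{\gamma_i}(J_0)e_{\gamma_i})_i\big).$$

*Proof.* Restrict to classes with $r$ and $r\Delta\ge0$ bounded. There are finitely many up to twisting.

Take any two polarizations on the segment joining $J_0$ and $J$. By Lemmas 1(b) and 3, a tuple with $U\neq0$ has $Q\le-\delta\|\boldsymbol\mu\|^2$. By (7), such tuples with all $\Delta_i\ge0$ lie in a fixed finite set, and the $\gamma_i$ obey the same bounds as $\gamma$.

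By Lemma 1(a), validity of the formula is a symmetric and transitive relation on polarizations. The segment meets finitely many walls. It therefore suffices to treat a pair $(J_1,J_2)$ with $J_1$ arbitrarily close to $J_2$. By Lemma 1(b), only tuples with equal $J_2$-slopes then contribute. For these, $\sum_AU_A=\log\Pi_x(e)$, so the formula is the logarithm of (I2). ∎

We have
$$[e_\gamma,e_{\gamma'}]=\frac{\lambda^{\langle\gamma,\gamma'\rangle}-\lambda^{-\langle\gamma,\gamma'\rangle}}{\lambda-\lambda^{-1}}\,e_{\gamma+\gamma'}.$$
So whenever the inputs are regular at $\lambda=1$, Lemma 4 specializes to
$$h^J_{r,c}=\sum_\ell\frac1{\ell!}\sum_{\sum(r_i,c_i)=(r,c)}P\big(U(J_0\cdot\boldsymbol\mu,J\cdot\boldsymbol\mu);K\cdot\boldsymbol\mu\big)\,q^{-Q/2}\prod_ih^{J_0}_{r_i,c_i}. \tag{8}$$

### The Cremona map

Take $m=3$ and $r\ge2$, and abbreviate $\mathcal B_j=\mathcal B_{r,j}$. If $c$ has intersection numbers $(j_0,j_1,j_2,j_3)$ with $(H,E_1,E_2,E_3)$, then its intersection numbers with the primed basis are
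$$j_0'=2j_0-j_1-j_2-j_3,\quad j_1'=j_0-j_2-j_3,\quad j_2'=j_0-j_1-j_3,\quad j_3'=j_0-j_1-j_2.$$
For a vector $f=(f_j)_{j\in\mathbb Z/r}$ define
$$(Lf)_c=f_{j_0}\mathcal B_{j_1}\mathcal B_{j_2}\mathcal B_{j_3}-f_{j_0'}\mathcal B_{j_1'}\mathcal B_{j_2'}\mathcal B_{j_3'}.$$
At $\lambda=1$ put $\beta_{r,j}=\eta^rq^{j^2/2r}\mathcal B_{r,j}$, so that
$$\sum_{j\in\mathbb Z}\beta_{r,j}\zeta^j=\vartheta(\zeta)^r,\qquad\vartheta(\zeta)=\sum_{a\in\mathbb Z}q^{a^2/2}\zeta^a. \tag{9}$$

**Lemma 5.** *At $\lambda=1$, the linear map $L$ is injective for every $\tau\in\mathbb H$.*

*Proof.* Suppose $Lf=0$ and $f_{j_0}\ne0$. The set $\Sigma=\{j\in\mathbb Z/r:\mathcal B_j\ne0\}$ is nonempty by (9). For $j_3\in\Sigma$ and $s=j_0-j_3$, the equations give
$$\mathcal B_i\mathcal B_j=G(i+j)\,\mathcal B_{s-i}\mathcal B_{s-j}\qquad\text{for all }i,j,$$
for some function $G$. Hence $\Sigma$ is stable under $j\mapsto s-j$ for each $s\in j_0-\Sigma$. It is therefore stable under translation by $\Sigma-\Sigma$, so it is a coset of a subgroup.

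Suppose that subgroup has index $p>1$. By (9), the substitution $\zeta\mapsto\mathbf e(1/p)\zeta$ multiplies $\vartheta^r$ by a constant.

Otherwise $\Sigma=\mathbb Z/r$, and we may take $s=1$. Then $\varphi(j)=\mathcal B_j/\mathcal B_{j-1}$ satisfies $\varphi(i)\varphi(j)=G(i+j)$. So $\varphi(j)=C\omega^j$ with $\omega^r=1$, and (9) gives $\vartheta(\zeta)^r=C'\zeta\,\vartheta(\omega q^{1/r}\zeta)^r$.

By the triple product identity, the zero set of $\vartheta$ is $-q^{1/2+\mathbb Z}$. It is stable under multiplication by neither $\mathbf e(1/p)$ nor $\omega q^{1/r}$. Both cases are therefore impossible. ∎

**Proposition 6.** *All $\epsilon_\gamma(J)$ are regular at $\lambda=1$, and all $h^J_{r,c}$ converge on $\mathbb H$.*

*Proof.* We use induction on $r$; rank one is (I1). By (I3) and Lemmas 3 and 4, it is enough to treat $\mathbb P^2$ in rank $r$.

Let $f_c=\sum\epsilon_\gamma q^{n(\gamma)}$ on $\mathbb P^2$. Apply Lemma 4 to $(H,H')$, and (I3) to both blow-downs. This expresses $Lf$ through Lie brackets of invariants of smaller rank. So $Lf$ has coefficients in the local ring $\mathcal O$ of $\mathbb Q(\lambda)$ at $\lambda=1$.

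Each $\mathcal B_j$ is a unit among Puiseux series over $\mathcal O$. The components $(j,0,0,0)$ and $(0,-1,0,0)$ of $Lf$ are unit multiples of
$$f_j-(\mathcal B_j/\mathcal B_0)^3f_{2j}\quad(0<j<r),\qquad f_0-(\mathcal B_1/\mathcal B_0)f_1 .$$
The ratio $\mathcal B_j/\mathcal B_0$ has positive $q$-order $j(r-j)/2r$. So this system is invertible, and $f$ has coefficients in $\mathcal O$.

Now set $\lambda=1$. By (8), Lemma 3 and induction, $Lf$ converges on $\mathbb H$. By Cramer's rule, each $f_c$ is the expansion of a meromorphic function of a root of $q$ in the unit disc. By Lemma 5, at each $\tau$ some maximal minor of $L$ is nonzero. So there is no pole away from $q=0$, and the series converges. ∎

From now on $\lambda=1$.

## 4. The completion

For $J\in\mathcal H$, admissible $J_0$ and $0<t\le1/(4\pi\tau_2)$, define
$$Z^J_{r,c}(\tau,t)=\sum_\ell\frac1{\ell!}\sum_{\sum(r_i,c_i)=(r,c)}\Phi(J_0\cdot\boldsymbol\mu;J\cdot\boldsymbol\mu,K\cdot\boldsymbol\mu,K\cdot J,t)\,q^{-Q/2}\prod_ih^{J_0}_{r_i,c_i}(\tau). \tag{10}$$
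By (5) and Lemma 3, each term is at most a polynomial times $e^{-\pi\tau_2\delta\|\boldsymbol\mu\|^2}$. So the sum converges absolutely and may be differentiated termwise in $J$ and $t$.

A two-block partition decomposes $Q$ as $Q_A+Q_B+\nu^2$, where now $\nu\in\Lambda_{\mathbb R}$. Lemma 2 therefore gives, with $d$ the differential in $(J,t)$,
$$dZ^J_{r,c}=\frac12\sum_{\rm splittings}\sqrt{rr'r''}\;d\psi(J\cdot\nu,K\cdot\nu,K\cdot J,t)\;q^{-\nu^2/2}\,Z^J_{r',c'}Z^J_{r'',c''}. \tag{11}$$

**Lemma 7.** *The function $Z^J$ is independent of $J_0$. Moreover,*
$$Z^H_{r,c}=Z^{\mathbb P^2}_{r,c\cdot H}\prod_j\mathcal B_{r,c\cdot E_j},$$
*and likewise for $H'$ and the $E_j'$.*

*Proof.* Lemma 1(a), independence and (4) give, for any $x'$,
$$\Phi_I(x;y,\xi,\kappa,t)=\sum_{\mathcal P}\Phi_{\mathcal P}(x';y,\xi,\kappa,t)\prod_{A\in\mathcal P}P(U_A(x,x');\xi).$$
Insert this in (10) with $x'=J_1\cdot\boldsymbol\mu$, and sum each block using (8). This replaces $J_0$ by $J_1$. All the sums converge absolutely by Lemma 3.

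For the second claim take $J_0=J=H$. The exceptional components of the $c_i$ enter $\Phi$ only through $\xi=K\cdot\boldsymbol\mu$. So it suffices to prove, for every Lie polynomial $V$ and real $\xi$, that
$$\sum_{j_1+\dots+j_\ell=j}P\big(V;(\xi_i+j_i/r_i)_i\big)\prod_i\beta_{r_i,j_i}=P(V;\xi)\,\beta_{r,j}.$$
This follows by induction on brackets from the identities
$$\sum_{j'+j''=j}\beta_{r',j'}\beta_{r'',j''}=\beta_{r,j},\qquad\sum_{j'+j''=j}(r''j'-r'j'')\beta_{r',j'}\beta_{r'',j''}=0.$$
These follow from (9) and its derivative in $\zeta$. ∎

## 5. Modularity

For a function $F$ on $\Lambda/r\Lambda$ put $(\mathcal FF)_c=r^{-b/2}\sum_{c'}\mathbf e(-c\cdot c'/r)F_{c'}$. Call a family $F(\tau)$ *S-dual of rank $r$* if its *defect*
$$F(-1/\tau)-(-1)^{r-1}(-i\tau)^{-(b+2)/2}\mathcal FF(\tau)$$
vanishes. Until the proof of Theorem A, set $t=1/(4\pi\tau_2)$.

**Lemma 8.** *Let $J\in\mathcal H$ and $\alpha,\alpha'\in J^\perp$, and put*
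$$f_\tau(\nu)=\big((\alpha\cdot\nu)(\alpha'\cdot\nu)+t\,\alpha\cdot\alpha'\big)\,p_t(J\cdot\nu)\,q^{-\nu^2/2}.$$
*If $F',F''$ are S-dual of ranks $r',r''$, then $F_c=\sum_{c'+c''=c}f_\tau(\nu)F'_{c'}F''_{c''}$ is S-dual of rank $r=r'+r''$.*

*Proof.* Put $a=-i\tau$ and use orthonormal coordinates adapted to $J$. The factor of $f_\tau$ in the direction $J$ is $\sqrt{2\tau_2}\,e^{-\pi\bar as^2}$. The remaining factor is a combination of products, of total degree two, of
$$e^{-\pi as^2},\qquad se^{-\pi as^2},\qquad(s^2-t)e^{-\pi as^2}.$$
Replacing $\tau$ by $-1/\tau$ turns these four functions into their Fourier transforms multiplied by $a^{-1/2}$, $a^{1/2}$, $\pm ia^{3/2}$ and $-a^{5/2}$ respectively. Hence
$$f_{-1/\tau}=-a^{(b+2)/2}\,\widehat{f_\tau}.$$

Attach to a family of rank $r$ the distribution $\sum_{c\in\Lambda}F_c\,\delta_{c/\sqrt r}$. By Poisson summation, its Fourier transform is the distribution attached to $\mathcal FF$.

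The map $(c'/\sqrt{r'},c''/\sqrt{r''})\mapsto(c/\sqrt r,\nu)$ is an isometry. The distribution of $F$ is obtained by pairing the tensor product of those of $F'$ and $F''$ with the even Schwartz function $f_\tau$ in the variable $\nu$. Parseval's formula gives
$$(\mathcal FF)_c=\sum_{c'+c''=c}\widehat{f_\tau}(\nu)\,(\mathcal FF')_{c'}(\mathcal FF'')_{c''}.$$
The transformation factors multiply to $-(-1)^{r-2}a^{(b+2)/2-(b+2)}$, as required. ∎

**Theorem 9.** *For every $X$ as in §3, every $J\in\mathcal H$ and every $r$, the family $\hat h^J_r(\tau)=Z^J_r(\tau,1/(4\pi\tau_2))$ is S-dual.*

For ample $J$ we may take $J_0=J$ in (10). So $\hat h_r^J$ is $h_r^J$ plus explicit terms built from smaller ranks.

*Proof.* We use induction on $r$, for all $X$ and $J$ at once. In rank one the function is $\eta^{-b-2}$, so let $r\ge2$.

Along a smooth path in $\mathcal H$, put $K^\perp=K-(K\cdot J)J$. By (6), the derivative of $\psi$ in (11) is
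$$-\big((K^\perp\cdot\nu)(\dot J\cdot\nu)+t\,K^\perp\cdot\dot J\big)\,p_t(J\cdot\nu).$$
By Lemma 8 and induction, the derivative of $\hat h^J_r$ along the path is S-dual. Hence the defect of $\hat h_r^J$ is independent of $J$.

Let $f(\tau)$ be the defect on $\mathbb P^2$. The theta transformation for $A_{r-1}$ reads
$$\mathcal B_{r,j}(-1/\tau)=(-i\tau)^{-1/2}r^{-1/2}\sum_{l\bmod r}\mathbf e(jl/r)\,\mathcal B_{r,l}(\tau).$$
By Lemma 7, the defect of $\hat h_r^H$ on $X$ is therefore
$$f_{c\cdot H}(\tau)\prod_j\mathcal B_{r,c\cdot E_j}(-1/\tau).$$
For $m=3$ the same holds for $H'$ and the $E_j'$, and the two defects are equal. Thus $f(\tau)$ lies in the kernel of $L$ at the point $-1/\tau$. Lemma 5 gives $f=0$. The defect then vanishes at $H$ on every $X$, and hence at every $J$. ∎

**Proof of Theorem A.** Convergence of $h_{r,c}$ is Proposition 6. We have $\sum_\nu e^{-\pi s\nu^2}\ll1+s^{-1/2}$. By induction, (1) converges absolutely, and $\hat h_{r,c}(\tau,w)$ has the following properties:

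- it is bounded in $w$, locally uniformly in $\tau$;
- it is continuous for $\operatorname{Im}w\le0$, and holomorphic in $(\tau,w)$ for $\operatorname{Im}w<0$;
- it tends to $h_{r,c}(\tau)$ as $\operatorname{Im}w\to-\infty$.

On $\mathbb P^2$ the arguments of $\Phi$ in (10) satisfy $x=y$, $\kappa=-3$ and $\xi=-3y$. Each term with $\ell\ge2$ tends to $0$ as $t\to0$. This follows from (5) if $y$ is nonconstant, and from the homogeneity of $P$ if $y$ is constant. By dominated convergence, $Z_{r,c}\to h_{r,c}$.

By (6) and (11),
$$\partial_tZ_{r,c}=\frac34\sum_{\rm splittings}\sqrt{rr'r''}\;p_t(\nu)\,q^{-\nu^2/2}\,Z_{r',c'}Z_{r'',c''}.$$
Put $u=1/(2\pi t)$ and $w=\tau-iu$. Then $p_t(\nu)q^{-\nu^2/2}=\sqrt u\,e^{-\pi iw\nu^2}$ and $dt=-du/(2\pi u^2)$. Integrating from $t=0$ gives exactly the recursion (1).

Hence $Z_{r,c}(\tau,1/(4\pi\tau_2))=\hat h_{r,c}(\tau,\bar\tau)$. Theorem 9 gives the second law of Theorem A on the set $w=\bar\tau$. The first law holds there too, since all exponents of $q$ in (10) are congruent to $-(r-1)c^2/2r-r/8$ modulo 1. A holomorphic function of $(\tau,w)$ that vanishes on $w=\bar\tau$ vanishes identically. ∎

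## 6. Mordell integrals and the circle method

**Lemma 10.** *For every $\tau_2>0$,*
$$\sum_{T\in\mathcal T_r}\int|W_T(x)|\,e^{2\pi\tau_2p_T(x)}dx<\infty. \tag{12}$$
*For $\operatorname{Im}w\le0$ and $0\le c<r$,*
$$\hat h_{r,c}(\tau,w)=\sum_{\substack{T\in\mathcal T_r\\c_T=c}}\int W_T(x)\,\mathbf e(-\tau p_T(x))\,e^{-\pi iw\sum_v(x_v^2+\nu_v^2)}dx. \tag{13}$$

*Proof.* There are finitely many tree shapes and choices of ranks, so fix these. The sum over the discriminants of the leaves is bounded uniformly in their degrees, by Proposition 6 and periodicity.

Choose the degrees successively, starting from the root. At each vertex, $\nu_v$ runs over an arithmetic progression of fixed step. The fraction at $v$ in $W_T$ is at most $x_v^2/(x_v^2+\nu_v^2)$, and the sum of this over the progression is $O(1+|x_v|)$. The Gaussian factor now gives (12).

For (13), insert the formula for smaller ranks into (1), and use
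$$(s-i(\tau-w))^{-3/2}=2\pi\int_{\mathbb R}x^2e^{-\pi sx^2+\pi i(\tau-w)x^2}dx.$$
The two trees become the branches of a new root, whose variable is $x$. The $s$-integral equals $1/\big(\pi\sum_v(x_v^2+\nu_v^2)\big)$, summed over the whole new tree. This produces $W_T$. Fubini's theorem applies by (12). ∎

**Proof of Theorem B.** Let $\tau=-d/k+iz/k^2$ with $\operatorname{Re}z>0$, so that $M\tau=a/k+i/z$. Let $w\to-i\infty$ in (2). Then $Mw\to a/k$, and (13) gives the transformation law at every cusp:
$$h_{r,c}(\tau)=\Big(\frac zk\Big)^{3/2}\sum_{T\in\mathcal T_r}\overline{\rho(M)_{c_T,c}}\ \mathbf e\Big(\frac{am_T}k\Big)\int W_T(x)\,e^{2\pi p_T(x)/z}dx.$$

Integrate the periodic function $h_{r,c}(\tau)\mathbf e(-n\tau)$ along Rademacher's path of order $N$ [Ap, Chapter 5]. On the arc belonging to $-d/k$, the variable $z$ moves clockwise along the circle $|z-\frac12|=\frac12$, between points $z',z''$ of modulus at most $\sqrt2\,k/N$. Thus
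$$\bar\chi(\gamma)=\sum_{k\le N}\sum_{d\in(\mathbb Z/k)^\times}\frac i{k^{7/2}}\sum_T\overline{\rho(M)_{c_T,c}}\ \mathbf e\Big(\frac{dn+am_T}k\Big)\int W_T(x)\int_{z'}^{z''}z^{3/2}e^{\frac{2\pi nz}{k^2}+\frac{2\pi p_T(x)}z}dz\,dx.$$
In the disc bounded by this circle, $\operatorname{Re}(1/z)\ge1$ and $|e^{2\pi nz/k^2}|\le e^{2\pi n}$.

Where $p_T(x)\le0$, replace the arc by its chord. There $|e^{2\pi p_T/z}|\le e^{2\pi p_T}$, so the inner integral is $O_n\big((k/N)^{5/2}e^{2\pi p_T}\big)$.

Where $p_T(x)>0$, complete the arc to the full circle. On the added arcs $\operatorname{Re}(1/z)=1$, so the error obeys the same bound.

By (12) with $\tau_2=1$ and the unitarity of $\rho$, the total error is
$$O_{n,r}\Big(\sum_{k\le N}k\cdot k^{-7/2}(k/N)^{5/2}\Big)=O_{n,r}(N^{-3/2}).$$
For $p>0$, the substitution $z\mapsto1/z$ and the standard Bessel integral give
$$\frac i{k^{7/2}}\oint z^{3/2}e^{2\pi nz/k^2+2\pi p/z}dz=\frac{2\pi}k\Big(\frac pn\Big)^{5/4}I_{5/2}\Big(\frac{4\pi\sqrt{np}}k\Big).$$
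Let $N\to\infty$. Absolute convergence follows from (12), together with $p_T\le r/8$, $|\mathrm{Kl}_k|\le k$ and $I_{5/2}(s)\ll s^{5/2}e^s$. ∎

**Proof of Corollary C.** We first compute the invariants with $\Delta=0$. A stable factor $F$ of a semistable sheaf with $\Delta=0$ also has $\Delta=0$. So $\operatorname{rk}(F)^2=\chi(F,F)\le1$, and the sheaf is $\mathcal O(j)^{\oplus s}$. Euler's identity gives
$$\sum_{s\ge0}\frac{\lambda^{s^2}Y^s}{[\mathrm{GL}_s]}=\exp\sum_{s\ge1}\frac{(-1)^{s-1}Y^s}{s(\lambda^s-\lambda^{-s})}.$$
Hence this class has $\bar\chi=(-1)^{s-1}/s^2$, and all other classes with $\Delta=0$ have $\bar\chi=0$.

In Theorem B, the terms with $k\ge2$ or $n_T>-r/8$ contribute $O(e^{(\pi-\delta)\sqrt D})$ for some $\delta>0$. In the remaining terms all leaves have $\Delta=0$, and
$$\mathrm{Kl}_1=(-1)^{r-1}r^{-1/2}\,\mathbf e(cc_T/r).$$
The tree with one leaf contributes
$$2\pi r^{-5/2}\Big(\frac r{8n}\Big)^{5/4}I_{5/2}(\pi\sqrt D)=\frac{e^{\pi\sqrt D}}{4D^{3/2}}\big(1+O(D^{-1/2})\big).$$

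For the other trees, $p_T=r/8-|x|^2/2$. Divide $p_T^{5/4}I_{5/2}(4\pi\sqrt{np_T})$ by its value at $x=0$. The quotient is $O(e^{-2\pi\sqrt D|x|^2/r})$, and for $|x|\le D^{-1/8}$ it equals
$$e^{-2\pi\sqrt D|x|^2/r}\big(1+O(|x|^2+\sqrt D|x|^4+D^{-1/2})\big).$$
By the bound in the proof of Lemma 10, trees with at least three leaves have relative size $O(D^{-1/2})$. Two-leaf trees with $\nu\ne0$ have relative size $O(D^{-3/4})$, because $\sum_{\nu\neq0}x^2/(x^2+\nu^2)\ll x^2$.

The remaining trees have leaves $\mathcal O^{\oplus s}$ and $\mathcal O^{\oplus(r-s)}$. Their relative contribution is
$$-r^2\sum_{s=1}^{r-1}\frac{3\sqrt{rs(r-s)}}{4\pi\,s^2(r-s)^2}\,\sqrt{\frac r2}\;D^{-1/4}+O(D^{-3/4})=-C_rD^{-1/4}+O(D^{-3/4}).\qquad∎$$

## References

- [Al] S. Alexandrov, *Rank N Vafa–Witten invariants, modularity and blow-up*, arXiv:2006.10074.
- [ABMP] S. Alexandrov, S. Banerjee, J. Manschot, B. Pioline, *Indefinite theta series and generalized error functions*, Selecta Math. 24 (2018).
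- [AMP] S. Alexandrov, J. Manschot, B. Pioline, *S-duality and refined BPS indices*, Comm. Math. Phys. 380 (2020).
- [Ap] T. Apostol, *Modular Functions and Dirichlet Series in Number Theory*, 2nd ed., Springer, 1990.
- [Ar] H. Argüz, *Mock modularity of log Gromov–Witten invariants: the mirror to ℙ²*, arXiv:2602.08153.
- [Br] K. Bringmann, *Asymptotics for rank partition functions*, Trans. Amer. Math. Soc. 361 (2009).
- [BM] K. Bringmann, J. Manschot, *From sheaves on ℙ² to a generalization of the Rademacher expansion*, arXiv:1006.0915.
- [BN] K. Bringmann, C. Nazaroglu, *An exact formula for U(3) Vafa–Witten invariants on ℙ²*, arXiv:1803.09270.
- [CM] A. Chattopadhyaya, J. Manschot, *Iterated integrals for generalized Appell functions*, arXiv:2609.26438, and their earlier work cited there.
- [G1] L. Göttsche, *The Betti numbers of the Hilbert scheme of points on a smooth projective surface*, Math. Ann. 286 (1990).
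- [G2] L. Göttsche, *Theta functions and Hodge numbers of moduli spaces of sheaves on rational surfaces*, Comm. Math. Phys. 206 (1999).
- [G3] L. Göttsche, *Verlinde-type formulas for rational surfaces*, arXiv:1609.07327.
- [HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.
- [J] D. Joyce, *Configurations in abelian categories IV*, Adv. Math. 217 (2008).
- [K] A. Klyachko, *Moduli of vector bundles and numbers of classes*, Funct. Anal. Appl. 25 (1991).
- [M1] J. Manschot, *Sheaves on ℙ² and generalized Appell functions*, Adv. Theor. Math. Phys. 21 (2017).
- [M2] J. Manschot, *Vafa–Witten theory and iterated integrals of modular forms*, arXiv:1709.10098.
- [MNVW] J. Minahan, D. Nemeschansky, C. Vafa, N. Warner, *E-strings and N=4 topological Yang–Mills theories*, Nuclear Phys. B 527 (1998).
- [Mo] S. Mozgovoy, *Invariants of moduli spaces of stable sheaves on ruled surfaces*, arXiv:1302.4134.
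- [T] Y. Toda, *Generalized Donaldson–Thomas invariants on the local projective plane*, arXiv:1405.3366.
- [VW] C. Vafa, E. Witten, *A strong coupling test of S-duality*, Nuclear Phys. B 431 (1994).
- [Y1] K. Yoshioka, *The Betti numbers of the moduli space of stable sheaves of rank 2 on ℙ²*, J. Reine Angew. Math. 453 (1994).
- [Y2] K. Yoshioka, *Chamber structure of polarizations and the moduli of stable sheaves on a ruled surface*, Internat. J. Math. 7 (1996).
- [Z] S. Zwegers, *Mock Theta Functions*, thesis, Utrecht, 2002.
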